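\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{defi}{Definition}[section]
\newtheorem{lem}[defi]{Lemma}
\newtheorem{theo}[defi]{Theorem}
\newtheorem{cor}[defi]{Corollary}
\newtheorem{pro}[defi]{Proposition}
\newtheorem{rem}[defi]{Remark}
\newtheorem{hyp}{Hypothesis}
\newtheorem{assump}{Assumption}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Hb}{\mathbb{H}}
\newcommand{\Ls}{\mathsf{L}}
\newcommand{\ds}{\mathsf{d}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\bxi}{\boldsymbol{\xi}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\step}[2]{\medskip\noindent$\diamond$ {\sc Step #1}: #2\\}
\newcommand{\topic}[1]{\medskip\noindent$\diamond$ {\bf (#1)}}

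\title[A L\'evy--Khintchine theorem for mean-field limits]{Mean-field limit of multi-agent systems over hypergraphs with independent weights: a L\'evy--Khintchine theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The mean-field limit of a multi-agent system over a hypergraph is a Vlasov equation when the weights are small and absolutely summable. We remove both restrictions. We consider diffusions coupled through an arbitrary hypergraph, directed or not and possibly of unbounded rank, with bounded measurable kernels and independent weights that may be signed, large or heavy-tailed. We assume that the weights around each agent obey the bounds of the classical limit theory of independent sums, and that no two given agents are likely to interact strongly. We prove that any finite group of agents is asymptotically independent in total variation, and that each agent follows a well-posed nonlinear equation whose force is given by a L\'evy--Khintchine formula. The drift term of this formula is the Vlasov force, its Gaussian term is the noise with memory of dynamical mean-field theory, and its jump term is the cavity equation of sparse networks. Every sequence of such systems has a subsequential limit of this form. On regular networks, the limit depends only on the limiting laws of the weighted degrees. As a special case we obtain, for diffusions, the universality conjectured by Geman and Hwang, under a finite variance assumption, together with its extension to $\alpha$-stable couplings proposed by Touboul.
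\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

A mean-field limit replaces the many forces acting on an agent by a single force, computed from the law of the population. For identical agents interacting in pairs, this is classical \cite{Szn}. The theory has since been extended to agents that are distinguished by their position in a weighted graph \cite{JPS}, and to group interactions encoded by hypergraphs \cite{APP,KX}. In particular, Ayi, Pouradier Duteil and Poyato \cite{APP} derived a Vlasov equation over hypergraphs of unbounded rank, for smooth kernels and under the dense scaling in which a hyperedge with $\ell+1$ members has weight $O(N^{-\ell})$. These results rest on two hypotheses.

\begin{hyp}[Small weights]\label{H1}
No single hyperedge exerts a force of order one.
\end{hyp}
\begin{hyp}[Absolute summability]\label{H2}
The absolute values of the weights around each agent have a bounded sum.
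\end{hyp}

Together, they place the force in the regime of the law of large numbers. Many networks lie outside this regime. In social systems an individual belongs to a few groups, each of which matters, and Hypothesis \ref{H1} fails. In neural networks and spin glasses, excitation and inhibition nearly cancel, and Hypothesis \ref{H2} fails. Both can fail when the weights are heavy-tailed. Some of these situations have a theory of their own, tied to a particular ensemble (see Section \ref{subsec:literature}). This leads to a basic question: \emph{what are all the possible mean-field limits of a system over a weighted hypergraph?}

We answer this question when the weights are independent and the agents are subject to noise. Given a hypergraph on $\{1,\ldots,N\}$ with a finite set of hyperedges $E$, we study the system
\begin{equation}\label{eq:system}
dX_i=b(X_i)\,dt+\sum_{e\in E,\ e\ni i}J_e\,K_{e,i}(X_e)\,dt+dB_i,\qquad i\in\{1,\ldots,N\},\quad t\in[0,T].
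\end{equation}
Here $X_i\in\R^d$, $X_e$ lists the states of the members of $e$, the $B_i$ are independent Brownian motions, and $T$ is arbitrary. The weights $J_e$ are independent real random variables, fixed in time. They need not be identically distributed, and they may be deterministic.

The limit is an equation for a family of laws $\lambda^\xi$, indexed by labels $\xi$. It states that an agent with label $\xi$ solves
\begin{equation}\label{eq:limit-sde}
dX=(b(X)+F)\,dt+dB,
\end{equation}
where the reaction $F$ of the network to an imposed trajectory $x$ is an infinitely divisible process, with characteristic functional
\begin{equation}\label{eq:LK}
\log\E\,\ee^{\ii\langle g,F\rangle}=\sum_{a}\Ls_a^\xi\,\E\Big[Z_w\big(\ee^{\ii w\langle g,K^0\rangle}-1\big)\Big],\qquad g\in L^2([0,T];\R^d).
\end{equation}
Inside the bracket, one hyperedge of kind $a$ and weight $w$ joins $x$ to independent solutions of the equation. The process $K^0$ is the force per unit weight that this hyperedge exerts on $x$, and the Girsanov density $Z_w$ accounts for the force that it exerts on its other members. The operator $\Ls_a^\xi$ is a L\'evy generator in the variable $w$, which also averages over the labels of those members. We call the family $(\Ls^\xi_a)$ a \emph{L\'evy hypergraphon}. Precise definitions are given in Section \ref{subsec:levy}.

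To state the assumptions, let $\chi(w):=\max\{-1,\min\{w,1\}\}$, and measure the size of a weight by
\[
\|J\|:=|\E\chi(J)|+\E\chi(J)^2.
\]
This is of order $|J|$ for a small deterministic weight, at most of order $\E J^2$ for a centered weight, and of order $\Pb(J\neq0)$ for a weight with values in $\{0,1\}$.

\begin{assump}[On the kernels and the initial data]\label{A1}
~
\begin{enumerate}[label=(\roman*)]
\item {\bf (Bounded kernels)}: There is a fixed set of \emph{kinds}. Each kind $a$ has an order $\ell=\ell(a)\geq0$ and Borel functions $K_a^0,\ldots,K_a^\ell:\R^{d(\ell+1)}\to\R^d$ bounded by $1$. There are finitely many kinds of each order, and the set of kinds is closed under permutations of the $\ell+1$ slots. Each hyperedge $e$ is a list $(j_0,\ldots,j_\ell)$ of distinct agents with a kind $a$, and $K_{e,j_r}(X_e)=K_a^r(X_{j_0},\ldots,X_{j_\ell})$.
\item {\bf (Free dynamics)}: The drift $b$ is Lipschitz. The initial data, the Brownian motions and the weights are mutually independent.
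\end{enumerate}
\end{assump}

\begin{assump}[On the weights]\label{A2}
~
\begin{enumerate}[label=(\roman*)]
\setcounter{enumi}{2}
\item {\bf (Bounded characteristics)}: There are $\beta_\ell>0$, with $\sum_\ell A^\ell\beta_\ell<\infty$ for every $A>0$, such that
\[
\sum_{e\ni i,\ |e|=\ell+1}\|J_e\|\leq\beta_\ell\qquad\text{for all } i,\ \ell.
\]
\item {\bf (Tightness)}: There is a function $\varrho$, with $\varrho(R)\to0$ as $R\to\infty$, such that
\[
\sum_{e\ni i}\Pb(|J_e|>R)\leq\varrho(R)\qquad\text{for all } i \text{ and } R\geq1.
\]
\end{enumerate}
\end{assump}

\begin{assump}[On the codegrees]\label{A3}
The following quantity tends to zero as $N\to\infty$:
\[
\kappa:=\max\Big\{\max_{e}\|J_e\|,\ \max_{i\neq j}\sum_{e\ni i,j}\|J_e\|\Big\}.
\]
\end{assump}

Undirected hyperedges correspond to $K^r_a(x)=K_\ell(x_r,(x_s)_{s\neq r})$, with $K_\ell$ symmetric in its last $\ell$ arguments. Directed hyperedges correspond to $K_a^r=0$ for all $r$ but one. Nothing else is assumed on the geometry of the hypergraph. Informally, our main result is the following.

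\begin{theo}\label{theo:main}
Under Assumptions \ref{A1}, \ref{A2} and \ref{A3}, the following statements hold.
\begin{enumerate}[label=(\roman*)]
\item Equation \eqref{eq:limit-sde}--\eqref{eq:LK} has a unique solution over every L\'evy hypergraphon.
\item The joint law of any $k$ agents of \eqref{eq:system} is asymptotically equal, in total variation on path space, to a product of solutions of \eqref{eq:limit-sde}--\eqref{eq:LK}.
\item For i.i.d.\ initial data with a fixed law, the empirical measure converges along a subsequence to $\int\lambda^\xi\,\varpi(d\xi)$, for some L\'evy hypergraphon and some law $\varpi$ of the labels.
\end{enumerate}
\end{theo}

The rigorous statements are Theorems \ref{theo:wellposed}, \ref{theo:finite} and \ref{theo:limit}. They imply a universality principle. If the weighted degrees $\sum_{e\ni i}J_e$ of each kind have a limit law that does not depend on $i$, then these laws determine the limit of the dynamics (Corollary \ref{cor:universality}). Corollary \ref{cor:GH} specializes this to the conjectures of \cite{GH,Tou}. The noise is essential in our proof, so our results do not contain the noiseless theorem of \cite{APP}.

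The paper is organized as follows. Section \ref{sec:prelim} reviews earlier work, introduces the functional setting and defines the limit equation. In Section \ref{sec:expansion} we prove the key estimate: on any time interval, the law of a group of agents is uniformly approximated by a finite sum of observables indexed by hypertrees. Section \ref{sec:wellposed} proves the well-posedness of the limit equation, and Section \ref{sec:limit} the mean-field limit. Section \ref{sec:conclusions} lists some open questions.

\medskip
\noindent{\bf Notation:} We write $\Cc:=C([0,T];\R^d)$ and $\Hb:=L^2([0,T];\R^d)$, with scalar product $\langle\cdot,\cdot\rangle$ and norm $\|\cdot\|_\Hb$. The number of members of $e$ is $|e|$. For a function $\psi$ of a weight $w$ and of other variables, $\|\psi\|_{C^k}:=\max_{j\leq k}\sup|\partial_w^j\psi|$. The norm $\|\cdot\|_{\rm TV}$ is dual to the supremum norm. Constants $C$ may depend on $T$, $(\beta_\ell)$, $\varrho$ and the number of kinds of each order, but never on the hypergraph.

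\section{Preliminaries}\label{sec:prelim}

\subsection{Limit theories on weighted networks}\label{subsec:literature}
We recall the closest results, according to the term of \eqref{eq:LK} to which they correspond.

\topic{Vlasov regime} Jabin, Poyato and Soler \cite{JPS} treated arbitrary graphs with small and absolutely summable weights, using observables indexed by trees. Quantitative propagation of independence in this regime is proved in \cite{LYZ}. Hypergraphs were considered in \cite{APP,KX}, and a hierarchy indexed by hypertrees is formulated in \cite{APP}.

\topic{Gaussian regime} For centered weights of size $N^{-1/2}$, dynamical mean-field theory \cite{SCS,SZ} predicts a Gaussian force with a memory term. It was proved for Gaussian matrices in \cite{BG95,BG97}, and for spherical $p$-spin models in \cite{BDG}. Universality for matrices with independent entries was obtained, under moment assumptions and for particular interactions, in \cite{AH,DG,DLZ,Tou}. Orthogonally invariant and deterministic matrices, which lie outside our setting, are studied in \cite{FMWW,GJKP}.

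\topic{Sparse regime} On graphs with degrees of order one, the limit is a diffusion on a random tree \cite{LRW1,ORS}, and a closed equation for the root and its neighbors is derived in \cite{LRW2}. Describing a neighbor by its response to an imposed trajectory is the dynamic cavity method \cite{KM,MP,NB}. Our equation is a form of this method.

\topic{Heavy tails} Geman and Hwang \cite{GH} conjectured that the limit of a randomly connected neural network is universal. Touboul \cite{Tou} reviews this program, proves averaged convergence in the Gaussian regime for sub-Gaussian couplings, and conjectures a limit driven by a self-consistent $\alpha$-stable process for heavy-tailed couplings. He proves that this equation has a solution for $\alpha\in(0,2)$, and that the solution is unique for $\alpha\in[1,2)$ when the drift is affine.

\medskip
For spectra of random matrices, a unification by L\'evy--Khintchine triplets is due to Jung \cite{Jung}. We know of no dynamical counterpart, even for graphs. Our proof uses several known ideas: short-time cluster expansions of Girsanov densities \cite{DR}, the tree bound for polymers \cite{KP}, the iteration of a short-time expansion with a priori bounds \cite{Spohn}, and iterated degree measures \cite{GR}. The main new point is an expansion in which each hyperedge costs $\|J_e\|$ rather than $\E|J_e|$, and which can be restarted at any time although the weights are then correlated with the past.

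\subsection{Functional setting}\label{subsec:setting}
All forces will be applied through changes of measure.

\begin{defi}[Blocks, agents and inputs]
A \emph{block} is a filtered probability space carrying finitely many pairs $(X_v,B_v)$ of continuous adapted $\R^d$-valued processes, called its members, such that $(B_v)_v$ is a standard Brownian motion for the filtration. An \emph{agent} is the law on $\Cc\times\Cc$ of a member of a block, and we regard it as a block. An \emph{input} is a bounded progressive process $h=(h_v)_v$. To apply it means to multiply the probability by
\[
\Ec(h):=\exp\Big(\sum_v\int_0^Th_v\cdot dB_v-\frac12\sum_v\int_0^Th_v\cdot h_v\,dt\Big),
\]
and to replace $B_v$ by $B_v-\int_0^\cdot h_v\,dt$.
\end{defi}

By Girsanov's theorem the result is again a block. Applying two inputs successively amounts to applying their sum. To \emph{attach} a hyperedge $e$ with weight $w$ until time $\tau$ means to apply the input $wK_{e,v}(X_e)\mathbf 1_{t\leq\tau}$, $v\in e$. By default $\tau=T$.

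The \emph{free agent} $\lambda_0^i$ is the law of $(X,B)$, where $dX=b(X)\,dt+dB$ and $X(0)$ has the law of $X_i(0)$. Given the weights, the unique weak solution of \eqref{eq:system} is obtained by attaching all the hyperedges to independent free agents. Note also the following substitution rule. If further inputs and observables involve a block only through one member $v$, then the block may be replaced by the agent ${\rm Law}(X_v,B_v)$.

\begin{lem}[Analytic dependence on the weights]\label{lem:analytic}
Let $h^1,\ldots,h^n$ be inputs on a block, and let $|f|\leq1$. Then $u(w):=\E[f\,\Ec(\sum_jw_jh^j)]$ is entire, and for $w\in\R^n$ and $\zeta\in\mathbb C^n$,
\[
|u(w+\zeta)|\leq\Big\|\exp\Big(\frac12\int_0^T\Big|\sum_j\zeta_jh^j\Big|^2dt\Big)\Big\|_{L^\infty}.
\]
In particular, each derivative of $u$ is bounded on $\R^n$ by a constant depending only on its order, on $n$, on $T$ and on the bounds of the $h^j$. For one hyperedge of order $\ell$, we have $\|u\|_{C^3}\leq C(\ell+1)^{3/2}$.
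\end{lem}

\begin{proof}
Applying the real input first, we may assume $w=0$. For real inputs $h',h''$ we have $|\Ec(h'+\ii h'')|=\Ec(h')\exp(\frac12\int|h''|^2)$ and $\E\,\Ec(h')=1$. This gives the bound. Analyticity follows from Morera's theorem, and the derivative bounds from Cauchy's inequalities.
\end{proof}

An \emph{environment} for an agent consists of an independent block $\Omega$ and of an input, acting on the agent and on $\Omega$, which is a progressive function of the trajectory $X$ of the agent and of $\omega\in\Omega$. We define
\[
\ds(\lambda,\lambda'):=\sup\big|\E_\lambda f(X,\omega)-\E_{\lambda'}f(X,\omega)\big|,
\]
where the expectations are taken after applying the input, and the supremum runs over all environments and all $|f|\leq1$. Thus, replacing one of the independent agents of a network changes the joint law of the trajectories by at most $\ds$ in total variation.

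\begin{lem}\label{lem:complete}
The function $\ds$ is a complete metric on agents, and convergence for $\ds$ implies weak convergence.
\end{lem}

\begin{proof}
Deterministic inputs give the quantities $\E_\lambda[f(X)\exp(\int h\cdot dB)]$, which determine $\lambda$. Hence $\ds$ is a metric. Let $(\lambda_n)$ be a Cauchy sequence. Its $X$-marginals converge in total variation, and its $B$-marginals are the Wiener measure. So it has a weak limit point $\lambda$, which is an agent.

Fix an environment with input $h$, and a function $f$. If $h$ is a step process, then $f\Ec(h)$ is measurable in $(X,\omega)$ and continuous in $B$. Weak convergence, together with the convergence of the $X$-marginals in total variation, allows passing to the limit for such integrands \cite{JM}. The uniform $L^2$ bound on $\Ec(h)$ gives uniform integrability. A general $h$ can be approximated by uniformly bounded step processes in $L^2(dt\,d\lambda\,d\Pb)$. Since $h$ depends on the agent only through $X$, this approximation also holds under $\lambda_n$ for large $n$. Hence $\E_{\lambda_n}f\to\E_\lambda f$ along the subsequence, and $\ds(\lambda_n,\lambda)\leq\limsup_m\ds(\lambda_n,\lambda_m)\to0$. All weak limit points therefore coincide.
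\end{proof}

\subsection{L\'evy hypergraphons and the limit equation}\label{subsec:levy}

\begin{defi}[L\'evy hypergraphon]\label{def:levy}
A L\'evy hypergraphon on a standard Borel space $\Xi$ assigns measurably to each $\xi\in\Xi$ a free agent $\lambda_0^\xi$ and, for each kind $a$ of order $\ell$, a signed measure $m_a^\xi$ on $\Xi^\ell$ and a positive measure $\sigma_a^\xi$ on $\Xi^\ell\times\R$. We require
\[
\sum_{\ell(a)=\ell}\big(\|m_a^\xi\|_{\rm TV}+\|\sigma_a^\xi\|_{\rm TV}\big)\leq\beta_\ell,\qquad\sum_a\sigma_a^\xi(|w|>R)\leq\varrho(R)\quad(R\geq1).
\]
Its generators act on functions $\psi(\bxi,w)$ by
\begin{equation}\label{eq:generator}
\Ls_a^\xi\psi:=\int\partial_w\psi(\bxi,0)\,dm_a^\xi+\int\frac{\psi(\bxi,w)-\psi(\bxi,0)-\chi(w)\,\partial_w\psi(\bxi,0)}{\chi(w)^2}\,d\sigma_a^\xi,
\end{equation}
where the last integrand equals $\frac12\partial_w^2\psi(\bxi,0)$ at $w=0$.
\end{defi}

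We have $|\Ls_a^\xi\psi|\leq3(\|m_a^\xi\|_{\rm TV}+\|\sigma_a^\xi\|_{\rm TV})\|\psi\|_{C^2}$.

A finite system defines a L\'evy hypergraphon on $\Xi=\{1,\ldots,N\}$. For each $e\ni i$, fix a listing $(i,\mathbf j(e,i))$ of $e$ that starts with $i$, and let $a(e,i)$ be the corresponding kind. Each such $e$ contributes $\E\chi(J_e)\,\delta_{\mathbf j(e,i)}$ to $m^i_{a(e,i)}$, and $\delta_{\mathbf j(e,i)}\otimes\chi^2\,{\rm Law}(J_e)$ to $\sigma^i_{a(e,i)}$. Equivalently,
\begin{equation}\label{eq:finite-generator}
\Ls_a^i\psi=\sum_{e\ni i,\ a(e,i)=a}\E\big[\psi(\mathbf j(e,i),J_e)-\psi(\mathbf j(e,i),0)\big].
\end{equation}

We now give a meaning to \eqref{eq:limit-sde}--\eqref{eq:LK}. Let $\lambda=(\lambda^\xi)_{\xi\in\Xi}$ be a measurable family of agents, and let $x\in\Cc$. Given a kind $a$ and $\bxi\in\Xi^\ell$, let $(Y_r,B_r)$, $1\leq r\leq\ell$, be independent with laws $\lambda^{\xi_r}$. Set
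\[
K^r(t):=K_a^r(x(t),Y_1(t),\ldots,Y_\ell(t)),\qquad Z_w:=\Ec\big((wK^r)_{1\leq r\leq\ell}\big).
\]
Let $\Pi_\lambda^\xi(x,\cdot)$ be the law on $\Hb$ with characteristic functional \eqref{eq:LK}.

\begin{defi}[Mean-field equation]\label{def:equation}
We denote by $\Phi(\lambda)^\xi$ the law of $(X,B-\int_0^\cdot F\,dt)$ under
\begin{equation}\label{eq:Phi}
\exp\Big(\int_0^TF\cdot dB-\frac12\|F\|_\Hb^2\Big)\,\Pi_\lambda^\xi(X,dF)\,\lambda_0^\xi(dX,dB).
\end{equation}
A \emph{solution} of \eqref{eq:limit-sde}--\eqref{eq:LK} is a measurable family of agents such that $\Phi(\lambda)=\lambda$.
\end{defi}

Proposition \ref{pro:Phi} shows that $\Pi_\lambda^\xi$ exists, that the It\^o integral makes sense, and that \eqref{eq:Phi} is a probability measure. Under this measure, $X$ solves \eqref{eq:limit-sde} with the Brownian motion $B-\int_0^\cdot F\,dt$.

\subsection{Some examples}\label{subsec:examples}
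Write $c:=\langle g,K^0\rangle$ and $U:=\sum_{r\geq1}\int_0^TK^r\cdot dB_r$. In the following examples, the weights of order $\ell$ are assumed to decay as required by Assumption \ref{A2}.

\topic{Small deterministic weights} The measure $m$ contributes $\ii\,\E c$ to \eqref{eq:LK}. If $\sigma=0$ and $m^\xi_\ell=w_\ell(\xi,\bxi)\,d\bxi$, then $F$ is the Vlasov force of \cite{APP}. Once the bounds of the kernels are absorbed in the weights, the dense scaling of \cite{APP} satisfies Assumptions \ref{A2} and \ref{A3}, with $\kappa=O(1/N)$.

\topic{Spin glasses on hypergraphs} Suppose that each agent lies in $D_\ell\to\infty$ hyperedges of order $\ell$, that two agents share $o(D_\ell)$ of them, and that $J_e=s_\ell D_\ell^{-1/2}g_e$, with $g_e$ i.i.d., centered and of variance one. In the limit, $\sigma_\ell=s_\ell^2\delta_0$, which contributes $s_\ell^2(\ii\,\E[cU]-\frac12\E c^2)$. Thus $F$ is Gaussian. Its mean $\sum_\ell s_\ell^2\,\E[K^0(t)U]$ is the memory term, which vanishes for directed hyperedges.

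\topic{Sparse and heavy-tailed weights} The restriction of $\sigma$ to $w\neq0$ produces a Poisson family of hyperedges with weights of order one, whose members react to $x$. This is the case for Erd\H os--R\'enyi hypergraphs with bounded mean degree. Weights in the domain of attraction of a stable law give infinitely many such hyperedges.

\section{Expansion over hypertrees}\label{sec:expansion}

In this section we work with slightly more general systems. A \emph{network} is a finite hypergraph with independent weights, in which each vertex $v$ is assigned an arbitrary agent $\lambda_0^v$. A set $S$ of $k$ vertices is \emph{marked}. The marked vertices are realized as members of an arbitrary block, and the other vertices as independent agents with laws $\lambda_0^v$. For a random variable $f$ on the block, with $|f|\leq1$, we denote by $\langle f\rangle_t$ its expectation when all the hyperedges are attached until time $t$, averaged over the weights.

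We fix the constants once and for all. Choose $\ell_0$ with $6\sum_{\ell>\ell_0}81^{\ell+1}\beta_\ell\leq\frac19$. Put $\varepsilon_0:=81^{-\ell_0-1}/18$, and choose $R\geq1$ with $\varrho(R)\leq\varepsilon_0/2$. A network is \emph{admissible} if, for all $v$ and $\ell$,
\begin{equation}\label{eq:admissible}
\sum_{e\ni v,\ |e|=\ell+1}\|J_e\|\leq3\beta_\ell,\qquad\sum_{e\ni v}\Pb(|J_e|>R)\leq\varepsilon_0.
\end{equation}
Since $\Pb(|J_e|>R)\leq\|J_e\|$, we can then fix $\delta\in(0,1]$ such that every admissible network satisfies
\begin{equation}\label{eq:small}
\sum_{e\ni v}81^{|e|}q_e\leq\frac13,\qquad q_e:=2\,\Pb(|J_e|>R)+R^2(3+\sqrt T)\sqrt\delta\,\|J_e\|.
\end{equation}

\begin{defi}[Forests and their observables]\label{def:forest}
A \emph{forest} $\Tc$ is built from $k$ roots by successively adding edges. Each edge has a kind, its slot $0$ is at an existing vertex, called its parent, and its other slots are at new vertices. The edges with a common parent are ordered. Each edge $e$ also carries a time $\tau_e\in[0,T]$ and a width $s_e>0$.

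Identify the roots with the marked members of a block, and give them labels. Given labels $\xi_v$ for the other vertices and weights $w_e$, place independent agents $\lambda_0^{\xi_v}$ at those vertices, attach each edge $e$ with weight $w_e$ until time $\tau_e$, and let $u_\Tc$ be the resulting expectation of $f$. Convolve $u_\Tc$ in each variable $w_e$ with the centered Gaussian density of variance $s_e^2$. Then, from the leaves to the roots, apply for each edge the generator of its kind at the label of its parent, in the variable $w_e$ and the labels of its new vertices. The result is the \emph{observable} $\Lambda_\Tc f$.
\end{defi}

The definition applies to any L\'evy hypergraphon, and to any network through \eqref{eq:finite-generator}.

\begin{theo}[Approximation by hypertrees]\label{theo:expansion}
For every $k\geq1$, $\eta>0$ and $t\in[0,T]$, there are finitely many forests $\Tc_j$ with $k$ roots, real numbers $c_j$ and a constant $C_{k,\eta}$ with the following property. For every admissible network with $k$ marked vertices, every block and every $|f|\leq1$,
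\[
\Big|\langle f\rangle_t-\sum_jc_j\Lambda_{\Tc_j}f\Big|\leq\eta+C_{k,\eta}\,\kappa.
\]
\end{theo}

\subsection{A short-time expansion}
Let $0\leq t_0<t_1\leq T$, with $t_1-t_0\leq\delta$. For $w,z\in\R^E$, let $u(w,z)$ be the expectation of $f$ when each $e$ acts with weight $w_e$ on $[0,t_0]$ and with weight $z_e$ on $(t_0,t_1]$. By inclusion--exclusion,
\begin{equation}\label{eq:mobius}
\langle f\rangle_{t_1}=\sum_{A\subset E}I_A,\qquad I_A:=\E\sum_{A'\subset A}(-1)^{|A\setminus A'|}\,u(J,J\mathbf 1_{A'}).
\end{equation}
We write $\|A\|:=\sum_{e\in A}|e|$. We say that $A$ is \emph{connected to $S$} if each of its hyperedges is joined to $S$ by a chain of intersecting hyperedges of $A$.

\begin{pro}\label{pro:cluster}
In an admissible network, $I_A=0$ unless $A$ is connected to $S$, and
\[
\sum_{A\subset E}2^{\|A\|}|I_A|\leq\ee^k.
\]
\end{pro}

\begin{proof}
\step{1}{Only connected sets contribute.}
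Let $V_1$ consist of $S$ and of the vertices joined to $S$ within $A$, and let $V_2$ be its complement. For $z$ supported in $A$, the Girsanov density is a product $Z_0Z_1Z_2$. The factor $Z_0$ comes from $[0,t_0]$. The factors $Z_1$ and $Z_2$ come from $(t_0,t_1]$. The first depends only on the block and the agents of $V_1$, and the second only on the agents of $V_2$. Integrate first over the agents of $V_2$. Since $Z_2$ has conditional mean one given their past up to $t_0$, it can be dropped. Thus $u(w,z)$ does not depend on $z_e$ for $e\subset V_2$. If $A$ contains such a hyperedge, the alternating sum in \eqref{eq:mobius} vanishes.

\step{2}{Bound on one term.}
Condition on the weights outside $A$. By independence, $I_A$ is obtained by applying to $u$, for each $e\in A$, the operator
\[
\mathsf D_eg:=\E[g(J_e,J_e)-g(J_e,0)]
\]
in the variables $(w_e,z_e)$. On the event $|J_e|\leq R$ we use the identity
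\[
g(J,J)-g(J,0)=J\,\partial_zg(0,0)+\int_0^J\!\!\int_0^1\big(J\,\partial_w\partial_zg+s\,\partial_z^2g\big)(rJ,rs)\,dr\,ds.
\]
We have $|\E[J_e\mathbf 1_{|J_e|\leq R}]|\leq R\|J_e\|$ and $\E[J_e^2\mathbf 1_{|J_e|\leq R}]\leq R^2\|J_e\|$. Hence $\mathsf D_eg$ is a sum of four integrals against signed measures on $\R^2$. The first has integrand $g$ and mass at most $2\,\Pb(|J_e|>R)$. The others have integrands $\partial_zg$, $\partial_w\partial_zg$ and $\partial_z^2g$, and masses at most $R^2\|J_e\|$.

We bound the resulting mixed derivatives of $u$ at an arbitrary real point. Let $d_v$ be the number of hyperedges of $A$ containing $v$, and put $r_e:=\max_{v\in e}d_v$. Consider the polydisc with radius $(Tr_e)^{-1/2}$ in $w_e$ and $(\delta r_e)^{-1/2}$ in $z_e$, for $e\in A$. Since $\sum_{e\in A,\,e\ni v}r_e^{-1/2}\leq\sqrt{d_v}$, Lemma \ref{lem:analytic} bounds $|u|$ on this polydisc by $\exp(\sum_vd_v)=\ee^{\|A\|}$. In Cauchy's inequality, the three derivatives above cost factors $\sqrt{\delta r_e}$, $\sqrt{\delta T}\,r_e$ and $2\delta r_e$. Therefore
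\begin{equation}\label{eq:term}
|I_A|\leq\prod_{e\in A}\ee^{|e|}\,r_e\,q_e.
\end{equation}

\step{3}{Reduction to polymers.}
Let $o$ range over the maps that choose an \emph{owner} $o(e)\in e$ for each $e\in A$, and let $n_v:=|o^{-1}(v)|$. Using $d^n\leq n!\,\ee^d$, we get
\[
\prod_{e\in A}r_e\leq\sum_o\prod_vd_v^{\,n_v}\leq\ee^{\|A\|}\sum_o\prod_vn_v!.
\]
The product of factorials counts the ways to order the hyperedges owned by each vertex. Call \emph{polymer} a vertex together with a nonempty ordered list of hyperedges containing it. The support $\bar\gamma$ of a polymer $\gamma$ is the union of these hyperedges. Its weight $p(\gamma)$ is the product over them of $p_e:=(2\ee^2)^{|e|}q_e$. A set $A$ connected to $S$, with owners and orderings, is encoded by a set of polymers whose supports are connected to $S$. So \eqref{eq:term} gives
\[
\sum_A2^{\|A\|}|I_A|\leq\sup_nW_n(S),
\]
where $W_n(S)$ is the sum of $\prod_\gamma p(\gamma)$ over all sets of at most $n$ polymers connected to $S$.

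\step{4}{Summation.}
By \eqref{eq:small} and $4\ee^3<81$, we have $\sum_{e\ni v}|e|\,\ee^{|e|}p_e\leq\frac13$. To specify a polymer of length $n$ with $v\in\bar\gamma$, we choose a position in the list, a hyperedge containing $v$ at this position, an owner in this hyperedge, and the $n-1$ other hyperedges. Thus
\[
\sum_{\gamma:\ v\in\bar\gamma}p(\gamma)\,\ee^{|\bar\gamma|}\leq\sum_{n\geq1}n\,3^{-n}\leq1.
\]
We claim that $W_n(S')\leq\ee^{|S'|}$ for every vertex set $S'$. This is clear for $n=0$. A set of at most $n$ polymers connected to $S'$ splits into the polymers $\gamma$ that meet $S'$ and, for each of them, a set of at most $n-1$ polymers connected to $\bar\gamma$. By induction,
\[
W_n(S')\leq\prod_{\gamma:\ \bar\gamma\cap S'\neq\emptyset}\big(1+p(\gamma)\,\ee^{|\bar\gamma|}\big)\leq\ee^{|S'|}.\qedhere
\]
\end{proof}

\subsection{Iteration in time}
By \eqref{eq:finite-generator}, the observable $\Lambda_\Tc f$ of a network is a sum over \emph{labelings}. A labeling sends each edge of $\Tc$ to a hyperedge that contains the image of its parent and has the right kind. Each term is bounded by $C_\Tc\prod\|J_e\|$, the product running over the images of the edges. A labeling is \emph{injective} if it uses no vertex and no hyperedge twice.

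\begin{lem}[Collisions]\label{lem:collisions}
In an admissible network, the sum of $\prod\|J_e\|$ over the labelings of $\Tc$ is at most $C_\Tc$. The sum over the non-injective labelings, or over those that use a prescribed hyperedge, is at most $C_\Tc\,\kappa$. The sum of $\prod_{e\in A}\|J_e\|$ over the sets $A$ connected to $S$, with $\|A\|\leq n$, that are not the image of an injective labeling is at most $C_{k,n}\,\kappa$.
\end{lem}

\begin{proof}
Choose the hyperedges one after the other, each containing a vertex already reached. Each choice contributes a bounded sum, by \eqref{eq:admissible}. In the exceptional cases, some hyperedge is either one of boundedly many given hyperedges or contains two vertices already reached. This choice contributes at most $C\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:expansion}]
For $t=0$, take the forest without edges. We show that if the statement holds at time $t_0$ for all $k$ and $\eta$, then it holds at any time $t_1\in(t_0,t_0+\delta]$ with $t_1\leq T$.

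\step{1}{Truncation.}
Choose $n$ with $2^{-n}\ee^k\leq\eta/3$. By Proposition \ref{pro:cluster}, we may restrict \eqref{eq:mobius} to sets connected to $S$ with $\|A\|\leq n$, at a cost $\eta/3$. By \eqref{eq:term} we have $|I_A|\leq C_n\prod_{e\in A}\|J_e\|$. So Lemma \ref{lem:collisions} allows keeping only the images of injective labelings, at a cost $C_{k,n}\kappa$. Each such set is obtained once for every way of ordering the edges at each parent. Hence the remaining sum is a fixed finite linear combination of sums over injective labelings of forests.

\step{2}{Smoothing.}
For $A'\subset A$ and $w\in\R^A$, let $u_{A,A'}(w)$ be the averaged expectation of $f$ in the following system. The hyperedges of $A'$ are attached with weights $w$ until $t_1$, those of $A\setminus A'$ with weights $w$ until $t_0$, and the others with their random weights until $t_0$. Then
\[
I_A=\E\,\psi_A(J_A),\qquad\psi_A:=\sum_{A'\subset A}(-1)^{|A\setminus A'|}u_{A,A'}.
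\]
The function $\psi_A$ vanishes as soon as one $w_e$ does. Therefore $I_A=(\prod_{e\in A}\Ls_e)\psi_A$, where $\Ls_e\psi:=\E[\psi(J_e)-\psi(0)]$ satisfies $|\Ls_e\psi|\leq3\|J_e\|\,\|\psi\|_{C^2}$.

By Lemma \ref{lem:analytic}, the derivatives of $\psi_A$ of order at most three in each variable are bounded by $C_n$. So convolving $\psi_A$ in each variable with a Gaussian density of variance $s^2$ changes $I_A$ by at most $C_n\,s\prod_{e\in A}\|J_e\|$. We fix $s$ so that the sum of these errors is at most $\eta/3$. After this smoothing, a uniform error $\eta'$ on the functions $u_{A,A'}$ changes the whole sum by at most $C_{k,n,s}\,\eta'$.

\step{3}{Use of the statement at time $t_0$.}
Fix $A$, $A'$ and $w$. Form a new block by joining the agents of the new vertices of $A$ to the old block, and attaching the hyperedges of $A$ as in Step 2. Then $u_{A,A'}(w)$ is the quantity $\langle f\rangle_{t_0}$ for this block, in the admissible network from which $A$ has been removed, with at most $k+n$ marked vertices.

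Choose $\eta'$ with $C_{k,n,s}\,\eta'\leq\eta/3$. By the induction hypothesis, $u_{A,A'}(w)$ is within $\eta'+C\kappa$ of a combination of observables $\Lambda_{\Tc'}f$. The forests and the coefficients do not depend on the block, so they do not depend on $w$ or on the labeling. By Lemma \ref{lem:collisions}, we may compute these observables in the full network, at a cost $C\kappa$. At a further cost $C\kappa$, we may extend the sums of Step 1 to all labelings, using independent copies of the agents. Since inputs add up, each resulting term is the observable of the forest obtained by grafting $\Tc'$ onto the first forest, whose edges have width $s$ and times $t_0$ or $t_1$. The total error is at most $\eta+C_{k,\eta}\kappa$.
\end{proof}

\section{Well-posedness of the mean-field equation}\label{sec:wellposed}

Throughout this section we fix a L\'evy hypergraphon. We first approximate $\Phi$ by maps that involve finitely many neighbors, and then apply Theorem \ref{theo:expansion} to their iterates.

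\subsection{Properties of the mean-field map}
Let $\theta\in(0,1)$, and omit the indices $a$ and $\xi$. Let $\bar\sigma$ be the marginal on $\Xi^\ell$ of $\mathbf 1_{|w|\leq\theta}\,\sigma$, and let $\bar m$ be $m$ minus the marginal of $\chi^{-1}\mathbf 1_{|w|>\theta}\,\sigma$. We define a finite positive measure on $\Xi^\ell\times\R$ by
\[
\nu^\theta:=\frac{\mathbf 1_{|w|>\theta}}{\chi^2}\,\sigma+\frac1{2\theta^2}\,\bar\sigma\otimes(\delta_\theta+\delta_{-\theta})+\frac1{\theta^2}\big(\bar m^+\otimes\delta_{\theta^2}+\bar m^-\otimes\delta_{-\theta^2}\big)
\]
if $\ell\leq1/\theta$, and by $\nu^\theta:=0$ otherwise. Set $\Ls^\theta\psi:=\int(\psi(\bxi,w)-\psi(\bxi,0))\,d\nu^\theta$.

For $\ell\leq1/\theta$, the operator $\Ls^\theta$ has the form \eqref{eq:generator} with the same $m$. Its measure $\chi^2\nu^\theta$ is obtained from $\sigma$ by moving mass inside $[-\theta,\theta]$ and adding the mass $\theta^2|\bar m|\leq\theta\mu$, where $\mu$ is the sum of $|m|$ and of the marginal of $\sigma$. Hence $\Ls^\theta$ satisfies the bounds of Definition \ref{def:levy} with $2\beta_\ell$ and $\varrho$. Moreover, for all $\ell$,
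\begin{equation}\label{eq:Ltheta}
|\Ls^\theta\psi-\Ls\psi|\leq C\theta\,(\ell+1)\,\|\mu\|_{\rm TV}\,\|\psi\|_{C^3}.
\end{equation}
As measures on $\Xi^\ell$, the marginals of $w\mathbf 1_{|w|\leq1}\nu^\theta$ and of $w^2\mathbf 1_{|w|\leq1}\nu^\theta$ are dominated in absolute value by $2\mu$.

Given a family of agents $\lambda$, consider the following \emph{Poisson star}. The root is the free agent $\lambda_0^\xi$. Draw a Poisson process of triples $(a,\bxi,w)$ with intensity $(\nu_a^{\xi,\theta})_a$. For each triple, attach a hyperedge of kind $a$ and weight $w$ between the root and new independent agents $\lambda^{\xi_1},\ldots,\lambda^{\xi_\ell}$. Let $\Phi^\theta(\lambda)^\xi$ be the resulting law of the root. We measure the distance between families by $\ds_\infty:=\sup_\xi\ds$. Replacing the leaves one at a time shows that $\Phi^\theta$ is Lipschitz for $\ds_\infty$.

\begin{pro}\label{pro:Phi}
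For every measurable family of agents $\lambda$, the family $\Phi(\lambda)$ of Definition \ref{def:equation} is a well-defined measurable family of agents, and $\ds_\infty(\Phi(\lambda),\Phi^\theta(\lambda))\leq C\theta$. In particular, $\Phi$ is uniformly continuous for $\ds_\infty$.
\end{pro}

\begin{proof}
\step{1}{The stars form a Cauchy family.}
Let $\theta'<\theta$. Place the root in an environment, and consider the star with intensity $s\nu^\theta+(1-s)\nu^{\theta'}$. The perturbation formula for Poisson processes \cite[Chapter 19]{LP} gives
\[
\frac{d}{ds}\E f=\sum_a(\Ls_a^{\xi,\theta}-\Ls_a^{\xi,\theta'})\psi_a,
\]
where $\psi_a(\bxi,w)$ is the expectation of $f$ with one additional hyperedge $(a,\bxi,w)$. By Lemma \ref{lem:analytic} and \eqref{eq:Ltheta}, the right-hand side is at most $C\theta\sum_\ell(\ell+1)^{5/2}\beta_\ell$ in absolute value. By Lemma \ref{lem:complete}, $\Phi^\theta(\lambda)^\xi$ converges for $\ds$ and weakly, at rate $C\theta$. It remains to identify the limit with \eqref{eq:Phi}.

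\step{2}{Convergence of the force.}
Let $Q^\theta$ be the law of the star when the inputs are applied to the leaves only, and let $F$ be the sum of the forces $wK^0$ on the root. Under $Q^\theta$, the root $(X,B)$ has law $\lambda_0^\xi$. Given the root, the hyperedges remain Poisson, and their members have the law tilted by $Z_w$. So $F$ has a conditional law $\Pi^\theta(X,\cdot)$, given by \eqref{eq:LK} with $\Ls^\theta$ in place of $\Ls$. Furthermore, $\Phi^\theta(\lambda)^\xi$ is the law of $(X,B-\int_0^\cdot F\,dt)$ under $\Ec(F)\,Q^\theta$.

Fix $x$. By \eqref{eq:Ltheta} and Lemma \ref{lem:analytic}, the characteristic functional of $\Pi^\theta(x,\cdot)$ converges to \eqref{eq:LK}. We check tightness in $\Hb$. The hyperedges with $|w|>1$ form a subset of a fixed finite Poisson process, so their contribution is tight. Let $F'$ be the contribution of the others. For $|w|\leq1$ we have $\|Z_w\|_{L^2}\leq\ee^{\ell T/2}$ and $\|Z_w-1\|_{L^2}\leq|w|\,\ee^{\ell T/2}$. Let $\mathsf P$ be an orthogonal projection of $\Hb$, and put $\epsilon_{\mathsf P}(a,\bxi):=(\E\|\mathsf PK^0\|_\Hb^4)^{1/4}\leq\sqrt T$. The formulas for the mean and the variance of a compound Poisson sum give
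\[
\|\E\,\mathsf PF'\|_\Hb+\E\|\mathsf PF'-\E\,\mathsf PF'\|_\Hb^2\leq C\sum_a\ee^{\ell T/2}\int\epsilon_{\mathsf P}\,d\mu_a^\xi.
\]
The right-hand side is finite and independent of $\theta$. By dominated convergence, it tends to zero along the projections onto the tails of an orthonormal basis. This proves tightness. Hence $\Pi_\lambda^\xi(x,\cdot)$ exists and is the weak limit of $\Pi^\theta(x,\cdot)$.

It follows that the law of $(X,B,F)$ under $Q^\theta$ converges to $\Pi^\xi_\lambda(X,dF)\lambda_0^\xi(dX,dB)$. In the limit, $B$ remains a Brownian motion for the filtration of $(X,B,\int_0^\cdot F\,dt)$, so $\int F\cdot dB$ is defined. This integral converges jointly in law. Indeed, let $F^\epsilon(t):=\epsilon^{-1}\int_{(t-\epsilon)^+}^tF$. By integration by parts, $\int F^\epsilon\cdot dB$ is a continuous function of $(B,F)$. Moreover, $F^\epsilon\to F$ uniformly on compact subsets of $\Hb$, so $\int(F-F^\epsilon)\cdot dB\to0$ in probability, uniformly in $\theta$.

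\step{3}{Uniform integrability of the densities.}
We now apply all the inputs. Let $M$ be the supremum of $\E\|F'\|_\Hb^2$ over all environments of the root. It is finite, since the number of hyperedges is a Poisson variable. By Mecke's formula \cite[Chapter 4]{LP}, in any environment,
\[
\E\|F'\|_\Hb^2=\sum_a\int_{|w|\leq1}\big(w\,\phi_a(\bxi,w)+w^2\,\E^{+}\|K^0\|_\Hb^2\big)\,d\nu_a^{\xi,\theta},\qquad\phi_a:=\E^{+}\langle K^0,F'\rangle.
\]
Here $\E^+$ refers to the star with one additional hyperedge $(a,\bxi,w)$, which is not counted in $F'$. This hyperedge can be regarded as part of the environment, so $|\phi_a|\leq\sqrt{TM}$. Differentiating in $w$ inserts a stochastic integral of variance at most $(\ell+1)T$, so $|\partial_w\phi_a|\leq T\sqrt{(\ell+1)M}$. Writing $\phi_a(\bxi,w)=\phi_a(\bxi,0)+O(|w|\sup|\partial_w\phi_a|)$, we obtain $M\leq C(1+\sqrt M)$. Hence $M\leq C$.

The contribution of the hyperedges with $|w|>1$ has norm at most $\sqrt T\sum|w|$, which is tight. Thus $\|F\|_\Hb$ is tight under the measures $\Ec(F)Q^\theta$. Under these measures, $\log\Ec(F)$ equals $\frac12\|F\|_\Hb^2$ plus the integral of $F$ against a Brownian motion, so it is tight as well. This means that $\Ec(F)$ is uniformly integrable under $Q^\theta$. Together with Step 2, it shows that \eqref{eq:Phi} is a probability measure and that $\Phi^\theta(\lambda)^\xi\to\Phi(\lambda)^\xi$ weakly. Measurability in $\xi$ passes to the limit.
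\end{proof}

\subsection{Fixed point argument}

\begin{pro}\label{pro:iterates}
Let $\Tc_j$ and $c_j$ be given by Theorem \ref{theo:expansion} for $k$, $\eta$ and $t=T$. Let $n$ exceed the depth of these forests. Let $\lambda$ be any measurable family of agents, and $\xi_1,\ldots,\xi_k\in\Xi$. Place independent agents $\Phi^n(\lambda)^{\xi_1},\ldots,\Phi^n(\lambda)^{\xi_k}$ in a common environment, and let $|f|\leq1$ be a function of their trajectories and of the environment. Then
\begin{equation}\label{eq:iterates}
\Big|\E f-\sum_jc_j\Lambda_{\Tc_j}f\Big|\leq\eta,
\end{equation}
where the observables are computed for the block formed by the free agents $\lambda_0^{\xi_r}$ in the same environment.
\end{pro}

\begin{proof}
We first replace $\Phi^n$ by $\Phi^{\theta_1}\circ\cdots\circ\Phi^{\theta_n}$. By the substitution rule, the $k$ agents are then the roots of independent Poisson hypertrees with $n$ generations. The hyperedges of generation $p$ have intensity $\nu^{\theta_p}$. The vertices of the last generation carry the agents $\lambda^\xi$, and all the others carry free agents.

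We realize these hypertrees as a mixture of admissible networks. Disintegrate $\nu_a^{\xi,\theta}=\pi(d\bxi)\,P(\bxi,dw)$, and let $M$ be large. At each vertex, draw hyperedges with intensity $M\pi$, and give them independent weights with laws $(1-M^{-1})\delta_0+M^{-1}P(\bxi,\cdot)$. By thinning, the hyperedges with nonzero weight that are connected to the roots form the original hypertrees.

Condition on the hyperedges and the labels, but not on the weights. We obtain a finite network with $\kappa\leq2/M$. At a given vertex, only finitely many of the sums in \eqref{eq:admissible} are nontrivial. Apart from one term due to the hyperedge leading to this vertex, each is a Poisson sum of terms bounded by $2/M$, with mean at most $2\beta_\ell$ or $\varepsilon_0/2$. By Chernoff's bound, \eqref{eq:admissible} fails at this vertex with probability at most $C\ee^{-cM}$, where $c$ and $C$ now depend on the $\theta_p$. The number of vertices has all its moments bounded by powers of $M$. So the network is admissible outside an event whose probability decays faster than any power of $M$.

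We apply Theorem \ref{theo:expansion} on the good event, and average. The non-injective labelings contribute $O(1/M)$, by Lemma \ref{lem:collisions}. The injective ones move away from the roots and do not reach the last generation. By Mecke's formula, their average is the observable computed with $\Ls^{\theta_p}$ in generation $p$. The bad event contributes $o(1)$. Letting $M\to\infty$, we obtain \eqref{eq:iterates} for $\Phi^{\theta_1}\circ\cdots\circ\Phi^{\theta_n}$, with these modified observables. Finally, we let $\theta_n,\ldots,\theta_1$ tend to zero in this order. The expectation converges by Proposition \ref{pro:Phi}, and the observables by \eqref{eq:Ltheta}.
\end{proof}

\begin{theo}[Well-posedness]\label{theo:wellposed}
Over every L\'evy hypergraphon, equation \eqref{eq:limit-sde}--\eqref{eq:LK} has a unique solution. It is the limit for $\ds_\infty$ of $\Phi^n(\lambda)$, uniformly with respect to the starting family $\lambda$. Independent agents distributed according to the solution satisfy \eqref{eq:iterates}.
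\end{theo}

\begin{proof}
Take $k=1$ in Proposition \ref{pro:iterates}. The sum in \eqref{eq:iterates} depends neither on $n$ nor on $\lambda$. Hence $\ds_\infty(\Phi^n(\lambda),\Phi^{n'}(\lambda'))\leq2\eta$ for all $\lambda,\lambda'$ and all large $n,n'$. By Lemma \ref{lem:complete}, the iterates converge to a measurable family that does not depend on $\lambda$. It is a fixed point because $\Phi$ is continuous, and any fixed point equals this limit. The last statement follows by taking $\lambda$ to be the solution in Proposition \ref{pro:iterates}.
\end{proof}

\section{Mean-field limit}\label{sec:limit}

We write $\lambda_X$ for the law of the trajectory of an agent $\lambda$. Laws and expectations for \eqref{eq:system} include the randomness of the weights, unless we condition on them.

\begin{theo}[Propagation of independence]\label{theo:finite}
For every $k$ there is a function $\omega_k$, with $\omega_k(\kappa)\to0$ as $\kappa\to0$, which depends only on $T$, $(\beta_\ell)$, $\varrho$ and the number of kinds of each order, and has the following property. Let \eqref{eq:system} satisfy Assumptions \ref{A1} and \ref{A2}, and let $(\lambda^{N,i})_{i\leq N}$ be the solution of \eqref{eq:limit-sde}--\eqref{eq:LK} over its L\'evy hypergraphon \eqref{eq:finite-generator}. Then, for all distinct $i_1,\ldots,i_k$,
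\[
\big\|{\rm Law}(X_{i_1},\ldots,X_{i_k})-\lambda_X^{N,i_1}\otimes\cdots\otimes\lambda_X^{N,i_k}\big\|_{\rm TV}\leq\omega_k(\kappa).
\]
Consequently, for every Borel function $f:\Cc\to[-1,1]$,
\begin{equation}\label{eq:empirical}
\E\Big|\frac1N\sum_{i=1}^N\big(f(X_i)-\lambda_X^{N,i}(f)\big)\Big|^2\leq\frac4N+4\,\omega_2(\kappa).
\end{equation}
\end{theo}

\begin{proof}
The system is an admissible network. We mark $i_1,\ldots,i_k$, and take their free agents as the block. Theorems \ref{theo:expansion} and \ref{theo:wellposed} compare the two laws with the same combination of observables. Their distance is thus at most $\omega_k(\kappa):=\inf_\eta(2\eta+C_{k,\eta}\kappa)$. Expanding the square gives \eqref{eq:empirical}.
\end{proof}

\begin{rem}[Quenched independence]
For $i\neq j$ and $|f|,|f'|\leq1$, we also have $\E\,|{\rm Cov}(f(X_i),f'(X_j)\mid J)|^2\to0$ uniformly as $\kappa\to0$. To see this, take four conditionally independent replicas of the system, with the same weights. They form a system in $\R^{4d}$ with kernels $\frac12(K,K,K,K)$ and weights $2J_e$, and $\|2J_e\|\leq8\|J_e\|$. With superscripts denoting replicas, the quantity of interest equals
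\[
\E\big[f(X_i^1)f(X_i^2)f'(X_j^1)f'(X_j^2)-2f(X_i^1)f(X_i^2)f'(X_j^1)f'(X_j^3)+f(X_i^1)f(X_i^3)f'(X_j^2)f'(X_j^4)\big].
\]
By Theorem \ref{theo:finite}, each term asymptotically factorizes between $i$ and $j$. The three products then cancel, because the replicas are exchangeable.
\end{rem}

We now let $N\to\infty$. Fix a countable set $\mathcal D\subset C_c^\infty(\R)$ that is dense in $C_c^2(\R)$ for the $C^2$ norm. Let $H$ be a forest with one root, whose edges carry functions $\psi_e\in\mathcal D$ instead of times and widths. Its \emph{hypertree density} at the agent $i$ is defined recursively by
\begin{equation}\label{eq:density}
t_H(i):=\prod_{e\text{ at the root}}\Ls_{a(e)}^i\Big[\psi_e(w)\prod_{r=1}^{\ell(a(e))}t_{H_{e,r}}(\xi_r)\Big],
\end{equation}
where $H_{e,r}$ is the subtree issued from the slot $r$ of $e$. The empty product equals $1$.

\begin{theo}[Mean-field limit]\label{theo:limit}
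Consider a sequence of systems \eqref{eq:system} satisfying Assumptions \ref{A1}, \ref{A2} and \ref{A3}, whose initial data are i.i.d.\ with a fixed law. There are a L\'evy hypergraphon on a compact metric space $\Xi$, with solution $(\lambda^\xi)$, and labels $\xi_i^N\in\Xi$ such that the following holds.
\begin{enumerate}[label=(\roman*)]
\item We have $\lambda^{N,i}=\lambda^{\xi_i^N}$, and $\xi\mapsto\lambda_X^\xi(f)$ is continuous for every bounded Borel function $f$.
\item There is a subsequence along which $\frac1N\sum_it_H(i)$ converges for every $H$. Along any such subsequence, $\frac1N\sum_i\delta_{\xi_i^N}$ has a weak limit $\varpi$, and for every bounded Borel function $f$,
\[
\frac1N\sum_{i=1}^Nf(X_i)\longrightarrow\int_\Xi\lambda_X^\xi(f)\,\varpi(d\xi)\qquad\text{in }L^2.
\]
\end{enumerate}
\end{theo}

\begin{proof}
\step{1}{The space of labels.}
There are countably many $H$, and $|t_H|\leq C_H$. Let $\xi_i^N:=(t_H(i))_H$, and let $\Xi$ be the closure of all these points in $\prod_H[-C_H,C_H]$. We regard the $t_H$ as coordinates on $\Xi$. A product of coordinates is a coordinate, obtained by gluing hypertrees at their roots. By the Stone--Weierstrass theorem, the coordinates span a dense subspace of $C(\Xi)$.

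\step{2}{The generators.}
The families of measures $(m_a,\sigma_a)_a$ on $\Xi^\ell$ and $\Xi^\ell\times\R$ that obey the bounds of Definition \ref{def:levy} form a compact metrizable set for weak convergence. The values
\begin{equation}\label{eq:tests}
\Ls_a\Big[\psi(w)\prod_rt_{H_r}(\xi_r)\Big],\qquad\psi\in\mathcal D,
\end{equation}
depend continuously on such a family. They also determine it. Indeed, by density they determine $\Ls_a[\psi(w)p(\bxi)]$ for all $\psi\in C_c^2$ and all continuous $p$. The functions $\psi=w^2\phi$, with $\phi\in C_c^\infty$, then give $\sigma_a$, and any $\psi$ with $\psi'(0)\neq0$ gives $m_a$.

Push the measures of the agent $i$ forward under $j\mapsto\xi_j^N$. By \eqref{eq:density}, the values \eqref{eq:tests} of the resulting family are coordinates of $\xi_i^N$. By compactness, for every $\xi\in\Xi$ there is a unique family whose values \eqref{eq:tests} are the corresponding coordinates of $\xi$, and it depends continuously on $\xi$. With the common free agent, this defines a L\'evy hypergraphon on $\Xi$. By construction, $(\lambda^{\xi_i^N})_i$ solves the equation over the $N$-th system, so it equals $(\lambda^{N,i})_i$ by uniqueness.

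\step{3}{Passing to the limit.}
Since all the free agents coincide, the functions $u_\Tc$ of Definition \ref{def:forest} do not depend on the labels. Thus $\Lambda_\Tc f$ is an iterated integral of bounded continuous functions against weakly continuous kernels, and it is continuous in the label of the root. By Theorem \ref{theo:wellposed}, $\lambda^\xi_X(f)$ is a uniform limit of combinations of such functions. This proves (i).

The subsequence in (ii) exists by a diagonal argument. By Step 1, the convergence of all the averages $\frac1N\sum_it_H(i)$ is equivalent to the weak convergence of $\frac1N\sum_i\delta_{\xi_i^N}$. The conclusion follows from (i) and \eqref{eq:empirical}.
\end{proof}

\begin{cor}[Universality]\label{cor:universality}
In the setting of Theorem \ref{theo:limit}, suppose that for each kind $a$ the weighted degree
\[
\sum_{e\ni i,\ a(e,i)=a}J_e
\]
converges in law, uniformly in $i$, to some law $\mathsf s_a$. Then $\mathsf s_a$ is infinitely divisible. Let $\lambda$ be the solution of \eqref{eq:limit-sde}--\eqref{eq:LK} with a single label and with the generators of the laws $\mathsf s_a$. Then $\frac1N\sum_if(X_i)\to\lambda_X(f)$ in $L^2$ for every bounded Borel function $f$, along the whole sequence.
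\end{cor}

\begin{proof}
For $c\in\R$ we have $|\E\,\ee^{\ii cJ_e}-1|\leq C_c\|J_e\|$. So the characteristic function of the weighted degree is $\exp(\Ls_a^i[\ee^{\ii cw}])+O_c(\kappa)$. By compactness and by uniqueness in the L\'evy--Khintchine formula, the total mass of $m_a^i$ and the $w$-marginal of $\sigma_a^i$ converge, uniformly in $i$, to the characteristics of $\mathsf s_a$. Denote by $\Ls_a$ the corresponding generator.

By induction on $H$ in \eqref{eq:density}, $t_H(i)\to\prod_e\Ls_{a(e)}\psi_e$ uniformly in $i$. Thus all the labels converge to one point $\xi_\infty\in\Xi$. By Step 2 above, the generators at $\xi_\infty$ are the $\Ls_a$, with all labels equal to $\xi_\infty$. Hence $\lambda^{\xi_\infty}=\lambda$, and Theorem \ref{theo:limit} applies with $\varpi=\delta_{\xi_\infty}$.
\end{proof}

\begin{cor}[Randomly connected neural networks]\label{cor:GH}
Let $d=1$, let $b$ be Lipschitz and let $\phi$ be bounded and Borel. Consider
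\[
dX_i=\Big(b(X_i)+\sum_{j=1}^NJ_{ij}\,\phi(X_j)\Big)dt+dB_i,
\]
with i.i.d.\ initial data of a fixed law and i.i.d.\ couplings $J_{ij}$, whose law may depend on $N$. Assume that $\sum_jJ_{1j}$ converges in law, and let $\ee^{\Psi}$ be the characteristic function of the limit. There is a unique $Q\in\mathcal P(\Cc)$ that is the law of the solution of $dX=(b(X)+F)\,dt+dB$, where $F$ is independent of $(X(0),B)$ and
\[
\log\E\,\ee^{\ii\langle g,F\rangle}=\int_\Cc\Psi\Big(\int_0^Tg(t)\,\phi(y(t))\,dt\Big)\,Q(dy).
\]
Moreover, the empirical measure of the trajectories converges weakly to $Q$ in probability.
\end{cor}

\begin{proof}
After rescaling the couplings, we may assume $|\phi|\leq1$. By the classical criterion for i.i.d.\ triangular arrays \cite{GK}, $N\,\E\chi(J_{12})$ converges, and the finite measures $N\chi^2\,{\rm Law}(J_{12})$ converge weakly. This gives Assumptions \ref{A2} and \ref{A3}, with $\kappa=O(1/N)$, and the hypothesis of Corollary \ref{cor:universality}.

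There are three kinds. The loops $J_{ii}$ have a vanishing weighted degree. The edges through which $i$ acts on another agent have $K^0=0$. For the edges acting on $i$, we have $Z_w=1$ and $K^0=\phi(Y_1)$. Thus \eqref{eq:LK} reduces to the stated formula, which involves neither $x$ nor the $B$-component of $\lambda$. Solutions $Q$ therefore correspond bijectively to fixed points of $\Phi$. We conclude by Theorem \ref{theo:wellposed} and Corollary \ref{cor:universality}.
\end{proof}

For $J_{ij}=\bar J/N+g_{ij}/\sqrt{a_N}$, with $g_{ij}$ centered of finite variance and either $a_N=N$ or $a_N\gg N$, this gives the limits conjectured in \cite{GH,Tou}, with no further moment assumption. For $J_{ij}=\bar J/N+N^{-1/\alpha}g_{ij}$, with $g_{ij}$ symmetric and $\Pb(|g_{ij}|>x)\sim x^{-\alpha}$, it gives the $\alpha$-stable limit conjectured in \cite{Tou}, and the uniqueness of this limit, for every $\alpha\in(0,2)$. Corollary \ref{cor:universality} also covers symmetric couplings and interactions of all orders.

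\section{Conclusions and perspectives}\label{sec:conclusions}

For diffusions over hypergraphs with independent weights, we have identified all the mean-field limits that can occur under the natural bounds on the weights. They are parametrized by L\'evy hypergraphons, and they are determined by hypertree densities. The Vlasov equation is the case in which the Gaussian and jump characteristics vanish. Several questions remain open.

Firstly, every estimate above uses Girsanov's theorem, and the constants degenerate as the noise vanishes. Without noise, we have no a priori bound on the memory term, and we do not know whether the limit equation is globally well posed, even for smooth kernels.

Secondly, we have made no attempt to quantify the moduli $\omega_k$, which deteriorate at each of the $T/\delta$ time steps. Sharp rates should depend on the regime. The long-time behavior of the limit equation, which includes glassy dynamics, is not addressed here.

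Lastly, Assumption \ref{A2} requires the total size of the hyperedges of order $\ell$ to decay faster than any exponential, as does the assumption on the kernels in \cite{APP}. It would be interesting to reach power-law distributions of hyperedge sizes, for which the expansion of Section \ref{sec:expansion} is no longer absolutely convergent.

\end{document}
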